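\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mom}{\mathbf{m}}
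\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\noindent\texttt{#1}}

\title{Global existence and non-uniqueness for the Boltzmann--Nordheim equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially inhomogeneous Boltzmann--Nordheim equation for hard-sphere bosons has global weak solutions for every nonnegative datum of finite mass and energy on $\T^3\times\R^3$. The solutions conserve mass, momentum and energy locally. They satisfy the entropy inequality with its full production term, except that for local equilibria of constant temperature we lose an arbitrarily small constant. Every nonzero datum has a continuum of such solutions, and weak--strong uniqueness fails.

To our knowledge, global existence for general large data was open even in the spatially homogeneous case. The proof is a Nash iteration in the velocity variable. Three thin plates of vanishing mass drive a prescribed collision at a prescribed rate, and a second, lower layer of particles makes that collision produce almost no entropy.
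\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann--Nordheim Model}
This paper concerns the kinetic equation for a dilute Bose gas, due to Nordheim \cite{Nor} and to Uehling and Uhlenbeck \cite{UU}:
\begin{equation}\label{eq:BN}
\pa_t f+v\cdot\nabla_x f=Q(f)\qquad\text{on }(0,\infty)\times\T^3\times\R^3 .
\end{equation}
Here $f\ge0$ is the phase space density and $\T^3=\R^3/\Z^3$. For hard spheres,
\[
Q(f)=\frac14\int_{\R^3}\int_{\mathbb S^2}|v-v_*|\Big[f'f_*'(1+f)(1+f_*)-ff_*(1+f')(1+f_*')\Big]\,d\sigma\,dv_* ,
\]
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The factors $1+f$ express the preference of bosons for occupied states. The quartic terms cancel, so $Q$ is cubic.

The velocities $(v_1,v_2,v_3,v_4):=(v,v',v_*,v_*')$ are consecutive vertices of a rectangle. The measure $d\mu=\frac14|v-v_*|\,d\sigma\,dv_*\,dv$ on rectangles is invariant under the eight dihedral relabelings of the vertices. Writing $\phi_i=\phi(v_i)$, we therefore have, for bounded and rapidly decaying $f$,
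\begin{equation}\label{eq:weakQ}
\int Q(f)\phi\,dv=\int J(f)\,\Box\phi\,d\mu,\qquad J(f):=\big(\tfrac12+f_1\big)f_2f_4,\qquad \Box\phi:=\phi_1-\phi_2+\phi_3-\phi_4 .
\end{equation}
The \emph{collision invariants}, that is, the linear combinations of $1$, $v$ and $|v|^2$, satisfy $\Box\phi=0$. Hence the moments
\[
\mom(f)=(\rho,m,\Pi,j):=\int\big(1,\;v,\;v\otimes v,\;v|v|^2\big)f\,dv
\]
formally obey the local conservation laws
\begin{equation}\label{eq:cons}
\pa_t\rho+\dv m=0,\qquad \pa_tm+\dv\Pi=0,\qquad \pa_t\tr\Pi+\dv j=0 .
\end{equation}
The entropy and its production are
\begin{align*}
S(f)&=\int\big[(1+f)\log(1+f)-f\log f\big]\,dv,\\
D(f)&=\frac14\int\Gamma\big(f_2f_4(1+f_1)(1+f_3),\,f_1f_3(1+f_2)(1+f_4)\big)\,d\mu ,
\end{align*}
where $\Gamma\ge0$ is the lower semicontinuous extension of $(a-b)\log(a/b)$ to $[0,\infty)^2$. We write $\cS$, $\cD$ and $\cE$ for the integrals of $S$, $D$ and $\tr\Pi$ over $\T^3$. Formally $\frac{d}{dt}\cS=\cD$, and $D$ vanishes on the translates of the Bose--Einstein distributions
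\[
M_{\alpha,\beta}(v)=\big(e^{\alpha+\beta|v|^2}-1\big)^{-1},\qquad \alpha\ge0,\quad\beta>0 .
\]

\subsection*{Background on the Boltzmann--Nordheim Equation}
The global theory for large data has been developed for solutions that are spatially homogeneous and isotropic in $v$. In that class, Lu constructed global measure solutions and studied their long-time behavior \cite{Lu04,Lu05}. Escobedo and Vel\'azquez proved finite time blowup and condensation \cite{EV}; see also \cite{Lu13,LuoLiu}.

Without isotropy, Briant and Einav proved local well-posedness for bounded homogeneous solutions \cite{BE}. Li and Lu obtained global homogeneous solutions under a smallness condition that forces the temperature to be very high \cite{LL}. The lack of a global existence result for general anisotropic data is discussed in \cite{LL,Cai}. For the inhomogeneous equation, Ouyang and Wu constructed global solutions near equilibrium and near vacuum \cite{OW}. Arkeryd and Nouri treated large bounded data, for truncated kernels, up to the time at which the $L^\infty$ norm blows up \cite{AN}.

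\subsection*{Comparison with Other Statistics and Motivating Question}
For classical particles, DiPerna and Lions constructed global renormalized solutions that satisfy the entropy inequality \cite{DL89,DL91}. For fermions, global solutions are due to Dolbeault \cite{Dol} and Lions \cite{Lions}. These theories start from a bound that excludes concentration, namely $f\log f\in L^1$ or $f\le1$. No such bound is available for bosons, whose entropy is sublinear. In addition, mass and energy do not control the cubic terms, even in the homogeneous case. This leaves the following question.
\begin{quote}
Does \eqref{eq:BN} have global weak solutions for large data that obey the conservation laws and the entropy inequality? If so, do these conditions determine the solution?
\end{quote}

\subsection*{Notions of solution}
Let $L^1_k=L^1(\R^3,(1+|v|^k)\,dv)$ and $\cL=L^1(\T^3;L^1_2)$. Every test function satisfies $|\Box\phi|\le C_\phi\,\omega$, where
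\[
\omega:=\min\big(1,\;|v_2-v_1|\,|v_4-v_1|\big)
\]
is the truncated area of the rectangle. We use the usual weak form \eqref{eq:weakQ} and require it to converge absolutely.

\begin{definition}\label{def:weak}
A nonnegative $f\in C(I;\cL)$ is a \textnormal{weak solution} on an interval $I$ if $\int_{I'}\int_{\T^3}\int J(f)\,\omega\,d\mu\,dx\,dt$ is finite for every compact $I'\subset I$, and
\[
\int_I\int_{\T^3}\Big(\int f\,(\pa_t\phi+v\cdot\nabla_x\phi)\,dv+\int J(f)\,\Box\phi\,d\mu\Big)dx\,dt=0
\]
for all $\phi\in C_c^\infty(\operatorname{int}I\times\T^3\times\R^3)$.
\end{definition}

\begin{definition}\label{def:adm}
An \textnormal{admissible solution} with datum $f_0$ is a function $f\in C([0,\infty);\cL)$ with $f(0)=f_0$ which is a weak solution on $(0,\infty)$, whose moments are locally integrable and satisfy \eqref{eq:cons} on $(0,\infty)\times\T^3$, and for which
\begin{equation}\label{eq:H}
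\cS(f(t))\ge\cS(f_0)+\int_0^t\cD(f(s))\,ds\qquad\text{for all }t\ge0 .
\end{equation}
\end{definition}

\subsection{Main results and commentary}
We call $f_0$ an \emph{isothermal local equilibrium} if there is a single $\beta>0$ such that, for almost every $x$, the function $f_0(x,\cdot)$ is zero or a translate of some $M_{\alpha,\beta}$.

\begin{theorem}[\textbf{Global existence and non-uniqueness}]\label{thm:main}
Let $f_0\in\cL$ be nonnegative and not identically zero.
\begin{enumerate}[(i)]
\item If $f_0$ is not an isothermal local equilibrium, then there is a continuum of admissible solutions with datum $f_0$, no two of which agree on any open time interval.
\item If $f_0$ is an isothermal local equilibrium, the same holds with $\cS(f_0)$ replaced in \eqref{eq:H} by any smaller number.
\end{enumerate}
The solutions have smooth moments for $t>0$ and belong to $C((0,\infty)\times\T^3;L^1_3\cap L^p(\R^3))$ for all $1\le p<6/5$. If $f_0$ does not depend on $x$, neither do the solutions.
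\end{theorem}

In the homogeneous case, part (i) covers every datum of finite mass and energy that is not already an equilibrium.

Theorem \ref{thm:main} rests on an approximation result. For $K\ge1$, let $\cG_K$ be the set of Borel functions on $\R^3$ with
\[
K^{-1}e^{-K|v|^2}\le g(v)\le Ke^{-|v|^2/K}.
\]
Write $z=(t,x)$, and let $I$ be a compact interval. We call $g(z,v)$ \emph{regular} on $I$ if, for some $K$,
\[
g(z,\cdot)\in\cG_K\quad\text{and}\quad|g(z,v)-g(z',v)|\le K|z-z'|e^{-|v|^2/K}\qquad\text{for all }z,z'\in I\times\T^3 .
\]
A \emph{subsolution} is a regular function whose moments satisfy \eqref{eq:cons}. On a noncompact interval, these conditions are imposed on each compact subinterval. The collision operator does not appear in this definition.

\begin{theorem}[\textbf{Flexibility}]\label{thm:flex}
Let $g$ be a subsolution on a compact interval $I$, and let $\delta>0$. There is a weak solution $f$ on $I$, belonging to $C(I\times\T^3;L^1_3\cap L^p)$ for all $1\le p<6/5$, such that $f=g$ at the endpoints of $I$,
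\[
\mom(f)=\mom(g),\qquad\sup_z\|f-g\|_{L^1_3}\le\delta,\qquad\text{and}\qquad\int_{I'}\cD(f)\,dt\le\int_{I'}\cD(g)\,dt+\delta
\]
for every interval $I'\subset I$. If $g$ does not depend on $x$, neither does $f$.
\end{theorem}

For data in $\cL$ the collision integral may be infinite at $t=0$, and Definition \ref{def:adm} asks for its integrability only away from that time. The next statement shows that non-uniqueness does not come from this.

\begin{corollary}[\textbf{Failure of weak--strong uniqueness}]\label{cor:ws}
Let $f_0=f_0(v)\in\cG_K$ not be a translate of a Bose--Einstein distribution. For some $T>0$ there is a continuum of homogeneous weak solutions on the closed interval $[0,T]$ which have datum $f_0$, conserve mass, momentum and energy, and satisfy \eqref{eq:H} on $[0,T]$.
\end{corollary}

These data, which may be smooth, have a unique bounded conservative solution for a short time \cite{BE}.

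We point out the limits of the results. We do not know whether the loss in Theorem \ref{thm:main}(ii) can be removed. As in \cite{DL91}, inequality \eqref{eq:H} compares time $t$ with time $0$; we do not prove that the entropy is monotone. We also do not claim that our solutions are mild solutions, or that they describe the physical gas. Indeed, they never contain a Dirac mass, however low the temperature. Thus, once isotropy is dropped, the weak formulation, the conservation laws and \eqref{eq:H} do not force condensation in finite time.

\subsection{An outline of the proof}
The error $\pa_tg+v\cdot\nabla_xg-Q(g)$ of a subsolution annihilates the collision invariants. By duality, it is close to a finite sum of elementary collisions $\delta_{r_1}-\delta_{r_2}+\delta_{r_3}-\delta_{r_4}$, where $r$ is a rectangle. To create one of them, we add plates of size $\eps\times\eps\times\eps^2$ at $r_1$, $r_2$ and $r_4$. They are oriented so that three points, one from each plate, always form a right angle up to $O(\eps^2)$. The cubic term then acts at the rate $(\text{mass})^3/\eps^2$, so plates of mass $\eps^{2/3}$ have an effect of order one.

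Taken alone, this increment would also produce entropy at a rate of at least order one. However, the entropy produced by one collision is $\Box\log(1+1/f)$, which is small when $f$ is large at \emph{all four} vertices. We therefore cover the four vertices with a cushion of height $\eps^{-2}$ and radius $3\eps$. The cushion is too low to affect the collision operator, but high enough to suppress the production. Iterating gives Theorem \ref{thm:flex}.

It remains to find a subsolution that satisfies \eqref{eq:H} strictly. We gain entropy in an initial layer by relaxing toward an isothermal state. Afterwards we follow an averaged Galerkin approximation of the compressible Euler equations, using densities close to local equilibrium. Any condensate is replaced by a cushioned spike. The remaining stress and energy flux are carried by particles of speed $V\gg1$ and mass $V^{-2}$, whose entropy production is $O(V^{-1}\log V)$.

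\subsection{Further literature and background}
The iteration goes back to Nash \cite{Nash} and was brought to fluid equations by De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS10}. Concentrated building blocks were used for Navier--Stokes by Buckmaster and Vicol \cite{BV}, and for nonnegative densities by Bru\`e, Colombo and De Lellis \cite{BCD}. Wiedemann proved existence for the incompressible Euler equations with arbitrary data by constructing a subsolution \cite{Wie}, and we divide the work in the same way.

Gismondi, Golding and Novack introduced Nash iteration for a collision operator and constructed stationary solutions of the isotropic Landau equation \cite{GGN}. We use their principle of canceling an error through the collisional self-interaction of a nonnegative increment of very small mass. Their increments interact in pairs through the Coulomb singularity. Ours interact in triples, at a distance, through the resonance condition. For the classical hard-sphere equation, a datum with two entropy solutions was recently constructed in \cite{OAI}.

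Some auxiliary devices are also known. The plates have the shape of Knapp's example in Fourier restriction. That a few fast particles can change high moments at almost no cost in entropy is familiar from moment closures \cite{Junk}. A Galerkin velocity is coupled to an exactly transported density in \cite{FNP}, and our smoothing argument is that of Meyers and Serrin \cite{MS}.

\section{Toolkit and cancellation mechanism}

\subsection{Collision integrals and entropy}
For a Borel function $h$ on $\R^3$, put
\[
\|h\|_{\rm C}=\sup_v\int\frac{|h(w)|}{|v-w|}\,dw,\qquad\|h\|_\sharp=\sup_\Xi\int_\Xi|h|\,d\mathcal H^2,
\]
where $\Xi$ ranges over all planes and spheres. Such a surface meets a ball of radius $R$ in area at most $4\pi R^2$. In particular, both norms are finite if $h$ is bounded by a Gaussian.

\begin{lemma}[\textbf{Product estimates}]\label{lem:prod}
Let $f,g,h\ge0$, and let $i,k,l\in\{1,2,3,4\}$ be distinct. Then
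\[
\int f_ig_kh_l\,d\mu\le\|f\|_{L^1}\|g\|_{\rm C}\|h\|_\sharp,\qquad\int f_2g_4\,d\mu=\pi\iint|v-w|f(v)g(w)\,dv\,dw .
\]
\end{lemma}
\begin{proof}
The identity follows from the definition and symmetry of $\mu$. For the inequality, we use
\begin{equation}\label{eq:carleman}
d\mu=\delta\big((v_2-v_1)\cdot(v_4-v_1)\big)\,dv_1\,dv_2\,dv_4=\frac{dv_i\,dv_k}{|v_i-v_k|}\,d\mathcal H^2(v_l).
\end{equation}
If $v_i$ and $v_k$ are opposite, then $v_l$ ranges over the sphere with that diameter, and the last expression is the definition of $\mu$. If they are adjacent, then $v_l$ ranges over a plane orthogonal to $v_i-v_k$, and it is Carleman's representation \cite{Car}. In both cases it equals the middle expression by the coarea formula.
\end{proof}

Set $\psi(y)=\log(1+1/y)\le1/y$ and $\Lambda=1+|v_2|^2+|v_4|^2=1+|v_1|^2+|v_3|^2$.

\begin{lemma}[\textbf{Continuity of the entropy and its production}]\label{lem:SD}
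\leavevmode
\begin{enumerate}[(i)]
\item $S$ is nonnegative, increasing and concave, and $|S(g)-S(h)|\le C\big(\int|v|^2|g-h|\,dv\big)^{3/5}$. Consequently $|\cS(g)-\cS(h)|\le C\|g-h\|_{\cL}^{3/5}$.
\item For $g\in\cG_K$ we have $|\Box\psi(g)|\le C_K\Lambda$ and
\begin{equation}\label{eq:D}
D(g)=\int J(g)\,\Box\psi(g)\,d\mu .
\end{equation}
On $\cG_K$, the functional $D$ is bounded and uniformly continuous for the $L^1$ distance.
\end{enumerate}
\end{lemma}
\begin{proof}
The integrand of $S$ is increasing and concave, has derivative $\psi$, and vanishes at $0$. Hence $|S(g)-S(h)|\le S(|g-h|)$. The integrand at $y$ lies below each tangent line $\lambda y-\log(1-e^{-\lambda})$. Taking $\lambda=\beta|v|^2$ gives $S(h)\le\beta\int|v|^2h+C\beta^{-3/2}$, and (i) follows by optimizing in $\beta$.

The logarithm in the definition of $D(g)$ equals $\Box\psi(g)$, so \eqref{eq:D} follows from the symmetries of $\mu$. Since $0\le\psi(g)\le C_K(1+|v|^2)$, the region $\Lambda>R$ contributes uniformly little for large $R$. On $\Lambda\le R$ the integrand is a Lipschitz function of $g_1,\dots,g_4$, and the marginals of $\mu$ have bounded densities.
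\end{proof}

The thirteen polynomials that define $\mom$ are linearly independent. We may therefore fix a linear map $\cB$ from moment vectors to $C_c^\infty(B_1)$ such that $\mom(\cB[\rho,m,\Pi,j])=(\rho,m,\Pi,j)$.

\subsection{A norm for the error}
Let $\cA$ be the set of continuous $\phi:\R^3\to\R$ with $|\Box\phi|\le\omega$ on all rectangles. Let $X$ be the space of signed measures with finite mass and second moment that annihilate the collision invariants, normed by
\[
\|\nu\|_X=\sup_{\phi\in\cA}\int\phi\,d\nu .
\]
For a rectangle $r$, put $[r]=\delta_{r_1}-\delta_{r_2}+\delta_{r_3}-\delta_{r_4}\in X$.

\begin{lemma}[\textbf{Approximate collision invariants}]\label{lem:inv}
For each $\phi\in\cA$ there is a collision invariant $\chi$ such that $|\phi-\chi|\le C(1+|v|^2)$ and $\phi-\chi$ is $C_R$-Lipschitz on each ball $B_R$. The constants do not depend on $\phi$. In particular, $\|\nu\|_X\le C\int(1+|v|^2)\,d|\nu|$.
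\end{lemma}
\begin{proof}
Mollification preserves $\cA$, so we may take $\phi$ smooth. Shrinking rectangles give $|\pa_e\pa_{e'}\phi|\le1$ for all orthonormal $e,e'$. Hence the trace-free part $A$ of $\nabla^2\phi$ is bounded by an absolute constant. Moreover, $\nabla\Delta\phi=\frac32\dv A$. Ne\v cas' inequality \cite{Nec},
\[
\inf_{c\in\R}\|u-c\|_{L^4(B_R)}\le C_R\|\nabla u\|_{W^{-1,4}(B_R)},
\]
applied to $u=\Delta\phi$, bounds $\nabla^2(\phi-c|v|^2/6)$ in $L^4(B_R)$ for some $c$. By the Poincar\'e and Morrey inequalities there is an invariant $\chi_R$ with $\|\phi-\chi_R\|_{C^1(B_R)}\le C_R$. For $R\ge1$ the polynomial $\chi_R-\chi_1$ is bounded on $B_1$, and hence in $C^1(B_R)$. So $\chi=\chi_1$ works for every $R$.

Let $N(R)=\sup_{B_R}|\phi-\chi|$. Each point of $B_{\sqrt2R}$ is the sum of two orthogonal vectors in $B_R$. Thus $N(\sqrt2R)\le2N(R)+N(1)+1$, which gives $N(R)\le CR^2$ for $R\ge1$.
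\end{proof}

\begin{lemma}[\textbf{Decomposition into elementary collisions}]\label{lem:dec}
Every $\nu\in X$ is a limit in $X$ of finite sums $\sum_kc_k[r^k]$, where the $r^k$ are nondegenerate, $c_k\ge0$, and $\sum_kc_k\,\omega(r^k)\le\|\nu\|_X$.
\end{lemma}
\begin{proof}
Let $\|\nu\|_X=1$. The convex hull of the measures $[r]/\omega(r)$ is symmetric, since a cyclic relabeling changes the sign of $[r]$. Suppose $\nu$ is not in its closure. By the Hahn--Banach theorem there is a continuous linear functional $\ell$ with $\ell(\nu)>1$ and $|\ell([r])|\le\omega(r)$ for all $r$.

Choose a basis $\chi^1,\dots,\chi^5$ of the invariants and compactly supported measures $\nu^1,\dots,\nu^5$ dual to it. Put $\hat\delta_v=\delta_v-\sum_i\chi^i(v)\nu^i\in X$. By Lemma \ref{lem:inv}, the map $v\mapsto\hat\delta_v$ is continuous and $\|\hat\delta_v\|_X\le C(1+|v|^2)$. We have $\nu=\int\hat\delta_v\,d\nu(v)$ as a Bochner integral in the completion of $X$, because the two sides agree on the norming set $\cA$. The function $\phi(v)=\ell(\hat\delta_v)$ satisfies $\Box\phi(r)=\ell([r])$, so it lies in $\cA$. Hence $\ell(\nu)=\int\phi\,d\nu\le1$, a contradiction.
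\end{proof}

For a subsolution $g$ on a compact interval $I$, define the error
\[
E(g)=\pa_tg+v\cdot\nabla_xg-Q(g).
\]
It is bounded by a Gaussian in $v$. By \eqref{eq:weakQ} and \eqref{eq:cons}, it lies in $X$ for almost every $z$. We abbreviate
\[
\|E\|=\int_{I\times\T^3}\|E(z)\|_X\,dz,\qquad\|J\|_\omega=\int_{I\times\T^3}\int|J|\,\omega\,d\mu\,dz .
\]

\subsection{Building blocks}

\begin{proposition}[\textbf{Plates and cushion}]\label{prop:blocks}
Let $r$ be a nondegenerate rectangle. For small $\eps>0$ there are bounded functions $W,Y\ge0$, supported within distance $3\eps$ of the vertices of $r$, with the following properties. Implicit constants depend only on $r$.
\begin{enumerate}[(i)]
\item $W$ and $Y$ tend to $0$ in $L^p$ for $1\le p<6/5$, and
\[
\|W\|_{L^1}\les\eps^{2/3},\quad\|W\|_{\rm C}\les\eps^{-1/3},\quad\|W\|_\sharp\les\eps^{-4/3},\qquad\|Y\|_{L^1}\les\eps,\quad\|Y\|_{\rm C}+\|Y\|_\sharp\les1 .
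\]
\item Uniformly in $\phi\in\cA$,
\[
\int W_1W_2W_4\,\Box\phi\,d\mu=\Box\phi(r)+O(\eps),\qquad\int W_1W_2W_4\,\omega\,d\mu=\omega(r)+O(\eps).
\]
\item On every rectangle with $W_1W_2W_4\ne0$, we have $Y_1=Y_2=Y_3=Y_4=\eps^{-2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We construct $W$ and $Y$, and then classify the rectangles that meet the plates three times.
\step{Step 1: Construction and proof of (i).}
Let $\xi=r_2-r_1$ and $\eta=r_4-r_1$, and put $n_1=\xi+\eta$, $n_2=\eta$, $n_4=\xi$. For $i\in\{1,2,4\}$ define the plate
\[
A_i=\{r_i+y:\ |y|\le\eps,\ |y\cdot n_i|\le\eps^2\}.
\]
Let $\Omega$ be the set of rectangles with $v_i\in A_i$ for $i=1,2,4$. Writing $v_i=r_i+y_i$, the right angle condition at $v_1$ reads
\begin{equation}\label{eq:angle}
n_4\cdot y_4+n_2\cdot y_2-n_1\cdot y_1+(y_2-y_1)\cdot(y_4-y_1)=0 .
\end{equation}
Suppose that $|y_i|\le\eps/10$ and $|y_i\cdot n_i|\le\eps^2/10$ for $i=1,2$. Then \eqref{eq:angle} describes a plane in $y_4$ at distance $O(\eps^2)$ from the origin. It meets the ball $|y_4|\le\eps$ in a disc of area at least $\eps^2$. On this disc \eqref{eq:angle} gives $|n_4\cdot y_4|\le\eps^2$, so that $v_4\in A_4$. By \eqref{eq:carleman}, $\mu(\Omega)\gtrsim\eps^4\eps^4\eps^2=\eps^{10}$. Set
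\[
W=(2\mu(\Omega))^{-1/3}\,\mathbf 1_{A_1\cup A_2\cup A_4},\qquad Y=\eps^{-2}\,\mathbf 1_U,\qquad U=\bigcup_{i=1}^4\overline{B}_{3\eps}(r_i).
\]
Then $W\les\eps^{-10/3}$. The indicator of a plate has integral $O(\eps^4)$ and $\sharp$-norm $O(\eps^2)$. Slicing the plate into discs shows that its $\rm C$-norm is $O(\eps^3)$. This proves the bounds on $W$, together with $\|W\|_{L^p}\les\eps^{4/p-10/3}$. The bounds on $Y$ follow by scaling.

\step{Step 2: Proof of (ii) and (iii).}
Suppose $W_1W_2W_4\neq0$. If $v_1,v_2,v_4$ lie in three different plates, then $v_1\in A_1$, because the triangle $r_1r_2r_4$ has acute angles at $r_2$ and $r_4$. The rectangle then belongs to $\Omega$ or to its image $\Omega'$ under $v_2\leftrightarrow v_4$, and $v_3=v_2+v_4-v_1$ is within $3\eps$ of $r_3$. Otherwise, two of the three points lie in the same plate. Then one side has length at most $2\eps$, so $v_3$ is within $2\eps$ of $v_2$ or $v_4$. In both cases all four vertices lie in $U$, which is (iii).

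On $\Omega\cup\Omega'$ the measure $W_1W_2W_4\,d\mu$ has total mass one. There $\omega=\omega(r)+O(\eps)$, and $\Box\phi=\Box\phi(r)+O(\eps)$ by Lemma \ref{lem:inv}. For the other rectangles we may assume by symmetry that $|v_4-v_1|\le2\eps$. Then $|\Box\phi|\le\omega\le2\eps|v_2-v_1|$. By \eqref{eq:carleman} their contribution is $\les\eps\|W\|_{L^1}^2\|W\|_\sharp\les\eps$.
\end{proof}

\subsection{Cancellation mechanism}

\begin{proposition}[\textbf{Creating one collision without producing entropy}]\label{prop:cancel}
Let $g$ be a subsolution on a compact interval $I$, let $0\le a\in C_c^\infty(\operatorname{int}I\times\T^3)$, and let $r,W,Y$ be as above. Put
\[
\kappa=\cB[\mom(W+Y)],\qquad\tilde g=g+a(z)\,(W+Y-\kappa)(v).
\]
For small $\eps$, the function $\tilde g$ is a subsolution with $\mom(\tilde g)=\mom(g)$. As $\eps\to0$,
\begin{enumerate}[(i)]
\item $\sup_z\|\tilde g-g\|_{L^1_3\cap L^p}\to0$ for $1\le p<6/5$;
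\item $\|E(\tilde g)-E(g)+a^3[r]\|\to0$;
\item $\|J(\tilde g)-J(g)\|_\omega\to\omega(r)\int a^3\,dz$;
\item $\int|D(\tilde g)-D(g)|\,dz\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Constants may depend on $g$, $a$ and $r$, but not on $\eps$ or $z$. Since $|\kappa|\les\eps^{2/3}\mathbf 1_{B_1}$, for small $\eps$ we have
\begin{equation}\label{eq:lower}
\tilde g\ge\tfrac12g+aY .
\end{equation}
Thus $\tilde g$ is regular. It has the same moments as $g$, and (i) follows from Proposition \ref{prop:blocks}(i).

\step{Step 1: Lower order terms.}
We claim that
\begin{equation}\label{eq:expand}
J(\tilde g)=J(g)+a^3W_1W_2W_4+\mathrm{Rem},\qquad\int|\mathrm{Rem}|\,\Lambda\,d\mu\les\eps^{1/3}.
\end{equation}
Expand $J(\tilde g)$ into products of $g,W,Y,\kappa$, and absorb $\Lambda\le(1+|v_2|^2)(1+|v_4|^2)$ into the factors. The factors $g,Y,\kappa$ have $\sharp$-norm $O(1)$. The factors $W,Y,\kappa$ have $L^1$ norm $O(\eps^{2/3})$. All four have $\rm C$-norm $O(\eps^{-1/3})$.

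A cubic term of $\mathrm{Rem}$ contains a factor other than $W$ and a factor other than $g$. If it contains $g$, we measure that factor in the $\sharp$-norm and a factor other than $g$ in $L^1$. If not, we measure a factor other than $W$ in the $\sharp$-norm and any second factor in $L^1$. In both cases Lemma \ref{lem:prod} gives $O(\eps^{2/3}\eps^{-1/3})$. The quadratic terms are $O(\eps^{2/3})$ by the same lemma.

\step{Step 2: The new error.}
Item (iii) follows from \eqref{eq:expand} and Proposition \ref{prop:blocks}(ii). Together with \eqref{eq:weakQ}, they also give $\|Q(\tilde g)-Q(g)-a^3[r]\|_X\les\eps^{1/3}$. The transport term $(\pa_ta+v\cdot\nabla_xa)(W+Y-\kappa)$ annihilates the invariants, because $\mom(W+Y-\kappa)=0$. Its $L^1_2$ norm is $O(\eps^{2/3})$. Now (ii) follows from Lemma \ref{lem:inv}.

\step{Step 3: The entropy production.}
By \eqref{eq:lower}, $|\Box\psi(\tilde g)|\les\Lambda$. So \eqref{eq:D} and \eqref{eq:expand} yield
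\[
D(\tilde g)=\int J(g)\,\Box\psi(\tilde g)\,d\mu+a^3\int W_1W_2W_4\,\Box\psi(\tilde g)\,d\mu+O(\eps^{1/3}).
\]
Since $\tilde g\to g$ pointwise away from the vertices of $r$, the first term tends to $D(g)$ in $L^1(dz)$ by dominated convergence. In the second term we may assume $a>0$. By Proposition \ref{prop:blocks}(iii) and \eqref{eq:lower}, we have $\psi(\tilde g)\le\eps^2/a$ at all four vertices. Lemma \ref{lem:prod} gives $\int W_1W_2W_4\,d\mu\les\eps^{-1}$. The second term is therefore $O(a^2\eps)$, and (iv) follows.
\end{proof}

\section{Iterative proposition and proof of the main theorems}

\subsection{The two main propositions}

\begin{proposition}[\textbf{Iterative proposition}]\label{prop:iter}
Let $g$ be a subsolution on a compact interval $I$, let $\delta>0$, and let $1\le p<6/5$. There is a subsolution $\tilde g$, equal to $g$ near the endpoints of $I$, such that $\mom(\tilde g)=\mom(g)$ and
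\begin{gather*}
\sup_z\|\tilde g-g\|_{L^1_3\cap L^p}\le\delta,\qquad\|E(\tilde g)\|\le\delta,\\
\|J(\tilde g)-J(g)\|_\omega\le\|E(g)\|+\delta,\qquad\int|D(\tilde g)-D(g)|\,dz\le\delta .
\end{gather*}
If $g$ does not depend on $x$, neither does $\tilde g$.
\end{proposition}

Fix $f_0$ as in Theorem \ref{thm:main}. Let $S_*=\cS(f_0)$ in case (i), and let $S_*$ be any number less than $\cS(f_0)$ in case (ii).

\begin{definition}\label{def:strict}
A density $g$ is \textnormal{strictly dissipative} if $g(t)\to f_0$ in $\cL$ as $t\to0$, and there are constants $c_1>c_2>0$ and a continuous nondecreasing $b:(0,\infty)\to(0,\infty)$ such that
\[
\cS(g(t))\ge S_*+c_1b(t),\qquad\int_0^t\cD(g)\,ds\le c_2b(t)\qquad\text{for all }t>0 .
\]
\end{definition}

\begin{remark}[\textbf{Stability}]\label{rem:stable}
Let $I_k=[2^k,2^{k+1}]$ and $\delta_k=2^{-|k|-3}(c_1-c_2)b(2^k)$ for $k\in\Z$. Consider a modification of $g$ that still tends to $f_0$. Suppose that it lowers $\cS$ by at most $\delta_k$ on $I_k$, and raises $\int_{I'}\cD$ by at most $\delta_k$ for each interval $I'\subset I_k$. Then it is again strictly dissipative, with constants $c_1-\frac18(c_1-c_2)$ and $c_2+\frac38(c_1-c_2)$.
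\end{remark}

\begin{proposition}[\textbf{Existence of a subsolution}]\label{prop:sub}
There is a strictly dissipative subsolution on $(0,\infty)$ with smooth moments. If $f_0$ does not depend on $x$, neither does the subsolution.
\end{proposition}

These propositions are proved in Sections \ref{sec:iter} and \ref{sec:sub}.

\subsection{Proof of Theorem \ref{thm:flex}}
Let $f^0=g$ and choose $p_q\uparrow6/5$. Obtain $f^{q+1}$ from $f^q$ by Proposition \ref{prop:iter}, with parameters $2^{-q-2}\delta$ and $p_q$. The increments are summable in $C(I\times\T^3;L^1_3\cap L^p)$ for each $p<6/5$. The limit $f\ge0$ has the same moments and endpoint values as $g$, and $\sup_z\|f-g\|_{L^1_3}\le\delta$.

For each $z$ we have $f^q\to f$ for almost every $v$, and hence at all four vertices of $\mu$-almost every rectangle. Moreover,
\begin{equation}\label{eq:Jsum}
\|J(f)-J(g)\|_\omega\le\sum_q\|J(f^{q+1})-J(f^q)\|_\omega\le\|E(g)\|+\delta .
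\end{equation}
Thus $\|J(f)\|_\omega<\infty$ and $\|J(f^q)-J(f)\|_\omega\to0$. For a test function $\phi$, the functions $\phi(z,\cdot)$ lie in a fixed multiple of $\cA$. Since $\|E(f^q)\|\to0$, we may pass to the limit in the weak form, and $f$ is a weak solution. Finally, Fatou's lemma gives
\[
\int_{I'}\cD(f)\,dt\le\liminf_{q\to\infty}\int_{I'}\cD(f^q)\,dt\le\int_{I'}\cD(g)\,dt+\delta .
\]
This proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $g$ be given by Proposition \ref{prop:sub}. Choose a function $a(t)$ that is smooth on each $I_k$, positive in its interior, and zero at its endpoints. For $\lambda\in[0,1]$ put
\[
g^\lambda=g+\lambda a(t)\,\cB[0,0,0,e_1].
\]
This changes only the moment $j$, and by a constant in $x$, so \eqref{eq:cons} still holds. If $a$ is small enough on each $I_k$, then $g^\lambda$ is a strictly dissipative subsolution, by Lemma \ref{lem:SD} and Remark \ref{rem:stable}.

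Apply Theorem \ref{thm:flex} to $g^\lambda$ on each $I_k$. The resulting solutions agree at the common endpoints, so together they form a weak solution $f^\lambda$ on $(0,\infty)$. If the tolerance on each $I_k$ is small enough, then $f^\lambda$ is strictly dissipative, again by Lemma \ref{lem:SD} and Remark \ref{rem:stable}. In particular, $f^\lambda(t)\to f_0$ in $\cL$ and $\cS(f^\lambda(t))\ge S_*+\int_0^t\cD(f^\lambda)$.

The moments of $f^\lambda$ are those of $g^\lambda$. They satisfy \eqref{eq:cons}, and they are smooth if we let $a$ vanish to infinite order at the points $2^k$. Since $j(f^\lambda)=j(g)+\lambda a(t)e_1$, different values of $\lambda$ give solutions that differ at every positive time other than the $2^k$.\qed

\subsection{Proof of Corollary \ref{cor:ws}}
By assumption, $\psi(f_0)$ is not a collision invariant. Hence there is $h\in C_c^\infty(\R^3)$ that annihilates the invariants and satisfies $\int h\,\psi(f_0)\,dv=3(D(f_0)+1)$. For a small dyadic $T$, the function $g=f_0+th$ is a subsolution on $[0,T]$, and on this interval
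\[
S(g(t))\ge S(f_0)+2(D(f_0)+1)t,\qquad D(g(t))\le D(f_0)+1 .
\]
Repeat the preceding proof on the intervals $I_k\subset(0,T]$, with $a$ Lipschitz on $[0,T]$ and with summable tolerances. Now $g^\lambda$ is regular on all of $[0,T]$. Summing \eqref{eq:Jsum} over $k$ shows that $\|J(f^\lambda)\|_\omega$ is finite on $[0,T]$.\qed

\section{Proof of Proposition \ref{prop:iter}}\label{sec:iter}
The error $E(g)$ is a Bochner integrable function of $z$ with values in $L^1_2\cap X$. Approximate it by a simple function, and apply Lemma \ref{lem:dec} to each of the finitely many values. Then approximate the resulting nonnegative coefficients in $L^1(dz)$ by cubes of nonnegative test functions. This gives nondegenerate rectangles $r^1,\dots,r^N$ and functions $0\le a_k\in C_c^\infty(\operatorname{int}I\times\T^3)$ with
\[
\Big\|E(g)-\sum_{k=1}^Na_k^3[r^k]\Big\|\le\frac\delta2,\qquad\sum_{k=1}^N\omega(r^k)\int a_k^3\,dz\le\|E(g)\|+\frac\delta2 .
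\]
If $g$ does not depend on $x$, we choose the $a_k$ independent of $x$.

Set $g^0=g$, and obtain $g^k$ by applying Proposition \ref{prop:cancel} to $g^{k-1}$, $a_k$ and $r^k$. At each step the earlier plates are part of a fixed subsolution. We can therefore choose $\eps$ so small that each of the four quantities in that proposition is within $\delta/(2N)$ of its limit. Summing over $k$ shows that $\tilde g=g^N$ has the required properties.\qed

\section{Proof of Proposition \ref{prop:sub}}\label{sec:sub}

We first reduce to a problem with no local energy equation, in which a positive stress may be added freely. We then solve that problem for large times and in an initial layer. Every construction in this section preserves independence of $x$.

\subsection{Relaxed pairs and fast particles}

\begin{definition}\label{def:relaxed}
A \textnormal{relaxed pair} on an interval consists of a density $h$ and a symmetric matrix field $\Sigma(z)$ with the following properties. The map $z\mapsto h(z,\cdot)$ is continuous into $L^1$ and takes each compact set into some $\cG_K$. The field $\Sigma$ is continuous, and $\Sigma-\Pi(h)$ is positive definite. With $\rho=\rho(h)$ and $m=m(h)$,
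\begin{equation}\label{eq:relaxed}
\pa_t\rho+\dv m=0,\qquad\pa_tm+\dv\Sigma=0,\qquad\int_{\T^3}\tr\Sigma\,dx=\cE(f_0).
\end{equation}
\end{definition}

\begin{lemma}[\textbf{From relaxed pairs to a subsolution}]\label{lem:complete}
Let $(h,\Sigma)$ be the concatenation of relaxed pairs on $(0,t_0]$ and $[t_0,\infty)$ that have the same $\rho$ and $m$ at $t_0$. If $h$ is strictly dissipative, then there is a strictly dissipative subsolution with smooth moments.
\end{lemma}
\begin{proof}
In this proof, ``small'' means smaller on each $I_k\times\T^3$ than a number that we may prescribe for each $k$.

\step{Step 1: Smoothing.}
The spatial means $\langle\rho\rangle$ and $\langle m\rangle$ are constant in time. Let $y=\Delta^{-1}(m(1)-\langle m\rangle)$ and
\[
\Psi(t)=\Delta^{-1}(\rho(1)-\langle\rho\rangle)\,\Id-(t-1)\big(\nabla y+\nabla y^T-(\dv y)\Id\big)+\int_1^t(t-s)\Sigma(s)\,ds .
\]
By \eqref{eq:relaxed},
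\[
\mathsf L\Psi:=(\dv\dv\Psi,\,-\pa_t\dv\Psi,\,\pa_t^2\Psi)=(\rho-\langle\rho\rangle,\,m-\langle m\rangle,\,\Sigma),
\]
and $\Psi$, $\pa_t\Psi$, $\dv\Psi$ are continuous. Conversely, every triple in the range of $\mathsf L$ solves the two differential equations in \eqref{eq:relaxed}.

Take a locally finite partition of unity $\zeta_l\in C_c^\infty((0,\infty))$, with one $\zeta_l$ equal to $1$ near $t_0$. Let $\mathsf Au=\sum_l\eta_l*(\zeta_lu)$, where the $\eta_l\ge0$ are mollifiers in $z$. Define the smooth fields
\[
(\rho^*,m^*,\Sigma^*)=(\langle\rho\rangle,\langle m\rangle,\lambda(t)\Id)+\mathsf L\mathsf A\Psi,
\]
with $\lambda$ chosen so that $\int\tr\Sigma^*=\cE(f_0)$. They satisfy \eqref{eq:relaxed}. The commutators
\[
\mathsf L(\zeta_l\Psi)-\zeta_l\mathsf L\Psi=(0,\,-\zeta_l'\dv\Psi,\,2\zeta_l'\pa_t\Psi+\zeta_l''\Psi)
\]
are continuous and sum to zero. Hence $(\rho^*,m^*,\Sigma^*)-\mathsf A(\rho,m,\Sigma)$ is small if the radii of the $\eta_l$ are small enough. Put
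\[
h^*=\mathsf Ah+\cB[\rho^*-\mathsf A\rho,\;m^*-\mathsf Am,\;0,\;0].
\]
The local Gaussian bounds on $\mathsf Ah$, and the local lower bounds on $\mathsf A(\Sigma-\Pi(h))$, are uniform for small radii. So $h^*$ is regular, has density $\rho^*$ and momentum $m^*$, and $R:=\Sigma^*-\Pi(h^*)$ is smooth and positive definite.

Outside an arbitrarily short interval around $t_0$, the difference $h^*-h$ is small in $L^1_2$. Inside it, $\cD(h^*)$ is bounded uniformly, and $\mathsf Ah$ is an average of nearby translates of $h$. There the lower bound on the entropy persists, up to a small loss, by concavity and the continuity of $b$. By Lemma \ref{lem:SD} and the argument of Remark \ref{rem:stable}, $h^*$ is strictly dissipative.

\step{Step 2: Fast particles.}
Let $j^*=-\nabla\Delta^{-1}\pa_t\tr\Sigma^*$, so that $(\rho^*,m^*,\Sigma^*,j^*)$ satisfies \eqref{eq:cons}. Put
\[
w=\big((\tr R)\Id+2R\big)^{-1}\big(j^*-j(h^*)\big).
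\]
For $V\ge2$, let $Z(z,\cdot)$ be $V^{-2}$ times the Gaussian probability density with mean $w$ and covariance $V^2R$. Then
\[
\mom(Z)=\big(0,0,R,j^*-j(h^*)\big)+V^{-2}\big(1,w,w\otimes w,w|w|^2\big).
\]
Set
\[
\hat h=h^*-V^{-2}\cB[1,w,w\otimes w,w|w|^2],\qquad g=\hat h+Z .
\]
Then $\mom(g)=(\rho^*,m^*,\Sigma^*,j^*)$, whatever the value of $V$.

The following estimates hold as $V\to\infty$, uniformly on compact sets of $z$. First, $\hat h$ stays in a fixed $\cG_K$, and $S(g)\ge S(\hat h)\to S(h^*)$. Next, $cV^{-5}e^{-C|v|^2/V^2}\le Z\le CV^{-5}$. Hence $g$ is bounded, and from $\psi(g)\le\psi(Z)$ we get
\[
0\le J(g)-J(\hat h)\les Z_2g_4+g_2Z_4+V^{-5}\hat h_2\hat h_4,\qquad|\Box\psi(g)|\les(1+V^{-2}\Lambda)\log V .
\]
Against the weight $(1+|v|)(1+|v|^2/V^2)$, the integral of $Z$ is $O(V^{-1})$ and that of $g$ is $O(1)$. By Lemma \ref{lem:prod} and \eqref{eq:D},
\[
D(g)=\int J(\hat h)\,\Box\psi(g)\,d\mu+O(V^{-1}\log V).
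\]
This tends to $D(h^*)$, because $g$ and $\hat h$ tend to $h^*$ uniformly and $\psi(g)\le\psi(\hat h)\les1+|v|^2$.

Now let $V=V(t)$ be smooth and large enough on each $I_k$. Then $g$ is a subsolution with smooth moments. Up to a small error, $\|g(t)-h^*(t)\|_{\cL}$ equals $\int\tr R\,dx=\cE(f_0)-\cE(h^*(t))$, which tends to $0$ as $t\to0$. By Remark \ref{rem:stable}, $g$ is strictly dissipative.
\end{proof}

\subsection{Equilibria and approximate condensates}
We recall the standard thermodynamics of the ideal Bose gas. For $\rho,\beta>0$, let $\alpha=\alpha(\rho,\beta)$ be the least $\alpha\ge0$ with $\int M_{\alpha,\beta}\le\rho$. It is continuous in $(\rho,\beta)$. Put
\[
M=M[\rho,\beta]=M_{\alpha,\beta},\qquad P=\tfrac13\int|v|^2M\,dv .
\]
The missing mass $\rho-\int M$ is the condensate, and it vanishes unless $\alpha=0$. The expansion $M=\sum_{l\ge1}e^{-l\alpha-l\beta|v|^2}$ shows that $P\le\rho/(2\beta)$, and that $P\ge c\rho/\beta$ when $\alpha>0$. For fixed $\rho$, the latter holds for all small $\beta$.

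Since $\psi(M)=\alpha+\beta|v|^2$, concavity gives
\begin{equation}\label{eq:tangent}
S(h)\le S(M)+\alpha(\rho'-\rho)+3\beta(P'-P)\qquad\text{if }\int h\le\rho'\text{ and }\tfrac13\int|v|^2h=P',
\end{equation}
with equality only for $h=M$. In particular, for fixed $\rho$ the continuous map $\beta\mapsto P$ is injective. It is therefore a decreasing bijection of $(0,\infty)$, and its inverse $\beta(\rho,P)$ is jointly continuous. Define
\[
s(\rho,P)=S\big(M[\rho,\beta(\rho,P)]\big).
\]
By \eqref{eq:tangent}, $s$ is concave and nondecreasing in both variables. It bounds the entropy of every density with mass $\rho$, mean velocity $u$ and pressure $\frac13\int|v-u|^2h=P$. Dilating $v$ shows that
\begin{equation}\label{eq:scaling}
s(\rho,P)=\rho\,s(1,P\rho^{-5/3}).
\end{equation}

\begin{lemma}[\textbf{Approximate equilibria}]\label{lem:equil}
For $\rho,\beta>0$ and $0<\eps<1$ there is a radial function $F_\eps[\rho,\beta]$ of mass $\rho$ with the following properties.
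\begin{enumerate}[(i)]
\item It is continuous in $(\eps,\rho,\beta,v)$, and lies in a fixed $\cG_K$ when $(\eps,\rho,\beta)$ ranges over a compact set.
\item $\int|v|^2F_\eps\le C(\beta^{-1}+\eps^2)\rho$, and $\int|v|^2|F_\eps-M[\rho,\beta]|\to0$ as $\eps\to0$.
\item $D(F_\eps)\les\eps^{1/2}$.
\end{enumerate}
The limit in (ii) and the bound in (iii) are locally uniform in $(\rho,\beta)$.
\end{lemma}
\begin{proof}
Fix a continuous radial $\varphi$ with $\mathbf 1_{B_{1/2}}\le\varphi\le\mathbf 1_{B_1}$. Set $\alpha_\eps=\max(\alpha,\eps^2)$ and
\[
F_\eps=M_{\alpha_\eps,\beta}+n(W+Y),\qquad W=\eps^{-3}\varphi(v/\eps),\qquad Y=\eps^{-5/2}\varphi(v/(6\eps)),
\]
where $0\le n\le C\rho$ is chosen to make the mass equal to $\rho$. Item (i) is immediate. Item (ii) holds because the added mass lies in $B_{6\eps}$ and $0\le M_{\alpha,\beta}-M_{\alpha_\eps,\beta}\le M_{0,\beta}-M_{\eps^2,\beta}$.

If $n=0$, then $D(F_\eps)=0$. Otherwise $\alpha_\eps=\eps^2$. Then $\psi(F_\eps)$ equals the invariant $\eps^2+\beta|v|^2$ outside $B_{6\eps}$, and lies between $0$ and this invariant inside. Hence $|\Box\psi(F_\eps)|\les\eps^2$ on every rectangle.

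From $e^y-1\ge ye^{y/2}$ we get $M_{\eps^2,\beta}\les\eps^{-1/2}|v|^{-3/2}e^{-\beta|v|^2/2}$. So $M_{\eps^2,\beta}$ and $Y$ have $\sharp$-norm $O(\eps^{-1/2})$. These two functions and $W$ all have $L^1$ norm $O(1)$ and $\rm C$-norm $O(\eps^{-1})$. By Lemma \ref{lem:prod}, every term of $J(F_\eps)$ other than $n^3W_1W_2W_4$ has integral $O(\eps^{-3/2})$, and so contributes $O(\eps^{1/2})$ to \eqref{eq:D}.

The remaining term has integral $O(n^3\eps^{-2})$. On its support all four vertices lie in $B_{3\eps}$, where $\psi(F_\eps)\le\eps^{5/2}/n$. Its contribution is $O(n^2\eps^{1/2})$.
\end{proof}

\subsection{Large times}

\begin{lemma}[\textbf{A nearly isentropic relaxed pair}]\label{lem:euler}
Let $h_0:\T^3\to\cG_K$ be continuous in $L^1$, with $\cE(h_0)<\cE(f_0)$, and let $\delta>0$. There is a relaxed pair $(h,\Sigma)$ on $[0,\infty)$ such that $h(0)$ has the same $\rho$ and $m$ as $h_0$, and
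\[
\inf_{t\ge0}\cS(h(t))\ge\cS(h_0)-\delta,\qquad\int_0^\infty\cD(h)\,dt\le\delta .
\]
\end{lemma}
\begin{proof}
Let $\rho_0,u_0,P_0$ be the density, mean velocity and pressure of $h_0$. Then $\cS(h_0)\le\int s(\rho_0,P_0)$ and $\cE(h_0)=\int(\rho_0|u_0|^2+3P_0)$.

\step{Step 1: A Galerkin approximation.}
Let $\mathcal V_N$ be the space of vector trigonometric polynomials of degree at most $N$ in each variable. Take as data trigonometric polynomials that are uniformly close to $\rho_0,u_0,P_0$, and let $N$ exceed their degree. We solve
\begin{gather*}
\pa_t\varrho+\dv(\varrho u)=0,\qquad\pa_t\varpi+u\cdot\nabla\varpi+\tfrac53\varpi\dv u=0,\qquad u(t)\in\mathcal V_N,\\
\int\big(\pa_t(\varrho u)+\dv(\varrho u\otimes u)+\nabla\varpi\big)\cdot\phi\,dx=0\qquad\text{for all }\phi\in\mathcal V_N .
\end{gather*}
The positive functions $\varrho$ and $\varpi$ are given explicitly by the flow of $u$. After changing variables by that flow, the system is a locally Lipschitz ordinary differential equation for the flow, in $C^1$, and for $u\in\mathcal V_N$. Its solution exists as long as $u$ remains bounded.

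Testing with $u$ shows that $\int(\varrho|u|^2+3\varpi)$ is conserved. The ratio $\varpi\varrho^{-5/3}$ is transported, so $\varrho$ has fixed mass and is bounded in $L^{5/3}$. The nonnegative functions with these two properties form a weakly compact set, and a nonzero element of $\mathcal V_N$ vanishes only on a null set. Hence $\int\varrho|u|^2\ge c\|u\|_{L^2}^2$ with $c$ independent of time, and the solution is global. By \eqref{eq:scaling}, $\int s(\varrho,\varpi)$ is conserved.

\step{Step 2: Averaging.}
Let $\bar\rho,\bar m,\bar\Pi,\bar P$ be the convolutions of $\varrho$, $\varrho u$, $\varrho u\otimes u+\varpi\Id$, $\varpi$ with the Fej\'er kernel of degree $N$. This kernel removes the residual of the Galerkin equation, so $(\bar\rho,\bar m,\bar\Pi)$ solves the two differential equations in \eqref{eq:relaxed} exactly. The kernel is also a probability density, so Jensen's inequality gives
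\[
\bar\Pi\ge\frac{\bar m\otimes\bar m}{\bar\rho}+\bar P\,\Id,\qquad\int s(\bar\rho,\bar P)\ge\int s(\varrho,\varpi).
\]

\step{Step 3: Matching the data.}
Fix a small $\sigma>0$. If the data in \texttt{Step 1} are accurate enough and $N$ is large, then
\[
(\rho',m')=(\rho_0,\rho_0u_0)-(1-\sigma)(\bar\rho,\bar m)(0)
\]
is as close as we wish to $\sigma(\rho_0,\rho_0u_0)$, uniformly. In particular $\rho'>0$. Let $G$ be the free transport of the local Maxwellian with density $\rho'$, momentum $m'$ and unit covariance. Its moments are continuous and satisfy \eqref{eq:cons}, and its energy is $O(\sigma)$. Put
\[
(\rho,m,\Sigma)=(1-\sigma)(\bar\rho,\bar m,\bar\Pi)+\big(\rho(G),m(G),\Pi(G)+\lambda\Id\big),\qquad P=(1-\sigma)\bar P,
\]
where the constant $\lambda$ is fixed by $\int\tr\Sigma=\cE(f_0)$. Since $\cE(h_0)<\cE(f_0)$, we have $\lambda>0$ for small $\sigma$ and accurate data. These fields satisfy \eqref{eq:relaxed} and have the required initial values.

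The map $(\rho,m)\mapsto m\otimes m/\rho$ is subadditive, so $\Sigma\ge m\otimes m/\rho+(P+\lambda)\Id$. Since $s$ is nonnegative, concave and nondecreasing, $s(\rho,P)\ge(1-\sigma)s(\bar\rho,\bar P)$. We may thus arrange that $\int s(\rho,P)\ge\cS(h_0)-\delta/2$ for all $t$. Finally, set
\[
h(z,v)=F_{\eps(t)}[\rho,\beta(\rho,P)](v-m/\rho).
\]
By Lemmas \ref{lem:SD} and \ref{lem:equil}, a sufficiently small continuous $\eps(t)>0$ gives $\Pi(h)<\Sigma$, $S(h)\ge s(\rho,P)-\delta/2$, and $D(h)\le\delta e^{-t}$.
\end{proof}

\subsection{The initial layer}
Near $t=0$ the density need not be bounded. We need a truncation that bounds $D$ while leaving $\rho$ and $m$ unchanged.

\begin{lemma}[\textbf{Truncation}]\label{lem:trunc}
For $L\ge2$ there is a continuous map $\Theta_L$ of the nonnegative cone of $L^1_2$ into itself with the following properties.
\begin{enumerate}[(i)]
\item $\Theta_L$ preserves $\rho$ and $m$, and $\Pi(\Theta_Lg)\le\Pi(g)+\frac2L\Id$.
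\item $\Theta_L$ takes each compact set not containing $0$ into some $\cG_K$, and $D(\Theta_Lg)\le C_L$ for all $g$.
\item Applied at each $x$, $\Theta_L$ tends to the identity as $L\to\infty$, uniformly on compact sets of nonnegative functions in $\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
Norms in this proof are in $L^1_2$. Set $\Theta_L0=0$, and let $g\ne0$ have mass $\rho$ and mean velocity $u$. We define two replacements for $g$.

Put $g^L=(1-\frac1L)\min(g,L)\mathbf 1_{B_L}$, so that $g-g^L$ has mass at least $\rho/L$. Let $g^{\rm a}$ be the sum of $g^L$ and the Gaussian of covariance $L^{-2}\Id$ that has the mass and momentum of $g-g^L$. Then
\[
\|g^{\rm a}\|\le2\|g\|,\qquad\|g^{\rm a}-g\|\le3\|g-g^L\|,\qquad\Pi(g^{\rm a})\le\Pi(g)+\rho L^{-2}\Id .
\]
By Lemma \ref{lem:equil}, we can choose continuous functions $\beta(\rho)$ and then $\eps(\rho)$ so that $g^{\rm b}=F_{\eps(\rho)}[\rho,\beta(\rho)](\cdot-u)$ satisfies
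\[
\int|v-u|^2g^{\rm b}\le\min(\rho,1/L),\qquad D(g^{\rm b})\le1 .
\]
In particular $\|g^{\rm b}\|\le2\|g\|$ and $\Pi(g^{\rm b})\le\Pi(g)+\frac1L\Id$.

Let $\lambda(g)\in[0,1]$ be continuous, equal to $1$ if $\rho\ge1/L$ and $\|g\|\le L$, and equal to $0$ if $\rho\le1/(2L)$ or $\|g\|\ge2L$. Define $\Theta_Lg=\lambda g^{\rm a}+(1-\lambda)g^{\rm b}$. This map is continuous and satisfies (i). Where $\lambda>0$, the masses and mean velocities used above range over compact sets that depend only on $L$. There $g^{\rm a}$ and $g^{\rm b}$ lie in some $\cG_{K(L)}$. Where $\lambda=0$, we have $\Theta_Lg=g^{\rm b}$. This proves (ii).

If $g_n\to g$ in $L^1_2$ and $L_n\to\infty$, the bounds above give $\Theta_{L_n}g_n\to g$ and $\|\Theta_{L_n}g_n\|\le2\|g_n\|$. A convergent sequence in $\cL$ has a subsequence that converges for almost every $x$ under an integrable majorant. So (iii) follows by dominated convergence.
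\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sub}]
We construct a pair to which Lemma \ref{lem:complete} applies.

\step{Step 1: Gaining entropy while saving energy.}
Let $\rho_0,u_0$ be the density and mean velocity of $f_0$. Integrals in $x$ in this step are over $\{\rho_0>0\}$. The function $\beta\mapsto\iint|v|^2M[\rho_0,\beta]\,dv\,dx$ is continuous and strictly decreasing from $\infty$ to $0$. Choose $\beta_0$ at which it equals $\iint|v-u_0|^2f_0$. Integrating \eqref{eq:tangent} in $x$ gives
\[
\cS(f_0)\le\int S(M[\rho_0,\beta_0])\,dx,
\]
with equality only if $f_0$ is an isothermal local equilibrium. In both cases of Theorem \ref{thm:main}, the right-hand side therefore exceeds $S_*$.

For a nonzero $g\ge0$ in $L^1_2$ with mass $\rho$ and mean velocity $u$, define $\Phi g=F_\eps[\rho,\beta](\cdot-u)$, and set $\Phi0=0$. This map preserves $\rho$ and $m$. It is continuous and satisfies $\|\Phi g\|_{L^1_2}\le C\|g\|_{L^1_2}$, so it also acts continuously on the nonnegative cone of $\cL$. Take $\beta$ slightly larger than $\beta_0$, and then $\eps$ small. By Lemma \ref{lem:equil}(ii), dominated convergence and Lemma \ref{lem:SD},
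\[
\cS(\Phi f_0)>S_*,\qquad\cE(\Phi f_0)<\cE(f_0).
\]

\step{Step 2: Averaging over restart times.}
Let $\cT_t$ be the semigroup of the Kolmogorov equation $\pa_tg+v\cdot\nabla_xg=\Delta_vg$. It is free transport followed by convolution in $(x,v)$ with a nondegenerate Gaussian probability density, periodized in $x$. It is strongly continuous on $\cL$ and, by concavity, does not decrease $\cS$. Its orbits satisfy the first two equations in \eqref{eq:cons}, and $\cE(\cT_tg)=\cE(g)+6t\|g\|_{L^1}$ for $g\ge0$. By continuity there are $\gamma>0$ and $t_*\in(0,1]$ with
\[
\cS(\Phi\cT_sf_0)\ge S_*+4\gamma,\qquad\cE(\Phi\cT_sf_0)\le\cE(f_0)-4\gamma\qquad\text{for }0\le s\le t_* .
\]

Let $\mathcal K$ be the closed convex hull in $\cL$ of all $\cT_tf_0$ and $\cT_t\Phi\cT_sf_0$ with $s,t\in[0,1]$. This set is compact. By Lemma \ref{lem:trunc}(iii), we can choose $L_k\to\infty$ such that, for $k\ge0$,
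\[
\sup_{g\in\mathcal K}|\cS(\Theta_{L_k}g)-\cS(g)|\le2^{-k-1}\gamma,\qquad6/L_k<2^{-k}\gamma .
\]
Only now do we choose times $t_*\ge t_0>t_1>\dots\to0$, with
\[
t_kC_{L_k}\le2^{-k-4}\gamma,\qquad6t_k\|f_0\|_{L^1}\le2^{-k}\gamma .
\]
Let $\theta$ be piecewise linear with $\theta(t_k)=2^{-k}$, and equal to $1$ after $t_0$. For $0<t\le t_0$ define
\[
H(t)=(1-\theta(t))\,\cT_tf_0+\int_0^t\cT_{t-s}\Phi\cT_sf_0\;\theta'(s)\,ds\in\mathcal K .
\]
This is the average, with respect to $\theta'(s)\,ds$, of the orbits of $f_0$ that are restarted by $\Phi$ at time $s$. Since $\Phi$ preserves $\rho$ and $m$, the moments of $H$ satisfy the first two equations in \eqref{eq:cons}. Also $H(t)\to f_0$ as $t\to0$. For $t\in[t_{k+1},t_k]$ we have $\theta(t)\ge2^{-k-1}$, and hence
\begin{equation}\label{eq:gain}
\cS(H(t))\ge S_*+4\gamma\theta(t),\qquad3\lambda(t):=\cE(f_0)-\cE(H(t))\ge4\gamma\theta(t)-2^{-k}\gamma>6/L_k .
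\end{equation}

For $t>0$, the function $H$ is positive and is continuous in $z$ with values in $L^1_2$. For the first term, and for the part $s\le t/2$ of the integral, this follows from the smoothness and Gaussian decay of the kernel. For $s\ge t/2$, the function $\Phi\cT_sf_0$ is continuous in $(s,x,v)$ and bounded by a Gaussian, and $\cT_{t-s}$ preserves these properties.

\step{Step 3: The relaxed pair.}
On $[t_{k+1},t_k]$ set $h=\Theta_{L_k}H$, except on a short initial subinterval, where we interpolate linearly from $\Theta_{L_{k+1}}H$ to $\Theta_{L_k}H$. Both functions lie in one $\cG_K$ on $[t_{k+1},t_k]\times\T^3$. We can thus make the subinterval so short that it contributes at most $2^{-k-4}\gamma$ to $\int\cD(h)\,dt$.

Put $\Sigma=\Pi(H)+\lambda(t)\Id$. By Lemma \ref{lem:trunc} and \eqref{eq:gain}, $(h,\Sigma)$ is a relaxed pair on $(0,t_0]$, and $h(t)\to f_0$ in $\cL$. For $t\in[t_{k+1},t_k]$, concavity and our choice of constants give
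\[
\cS(h(t))\ge S_*+3\gamma\theta(t),\qquad\int_0^t\cD(h)\,ds\le\sum_{l\ge k}2^{-l-3}\gamma\le\tfrac12\gamma\theta(t).
\]
Since $\Pi(h)<\Sigma$, we have $\cE(h(t_0))<\cE(f_0)$. Continue the pair on $[t_0,\infty)$ by Lemma \ref{lem:euler}, with $h_0=h(t_0)$ and $\delta=\gamma/2$. The concatenation is strictly dissipative with $b=\gamma\theta$, $c_1=2$ and $c_2=1$. Lemma \ref{lem:complete} now gives the required subsolution.
\end{proof}

\end{document}
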